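\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\title{Matchgates or Universality Over All Domain Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
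\maketitle

\begin{abstract}
Basis collapse theorems bound the number of Boolean wires that a matchgate algorithm on domain size $k$ needs. They leave open whether larger domains carry tractable gates of some other kind. We settle this for planar circuits built from a continuous family of gates. Take any connected group of unitary gates acting on neighboring sites of a line, with $k$ values per site, and any periodic product state that lies in a single sector of the dynamics. We prove that exactly one of two things happens. Either the circuits are matchgate circuits after a change of basis, with a number of wires per site bounded in terms of $k$ and the period, or they simulate arbitrary quantum circuits with constant overhead. Local expectation values are computable in polynomial time in the first case, and are $\#\mathsf P$-hard and $\mathsf{BQP}$-hard in the second. The Lie algebra generated on $n$ sites has dimension $O(n)$, $\Theta(n^2)$ or $2^{\Theta(n)}$. The gates may have arbitrary entries and arbitrary conservation laws.
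\end{abstract}

\section{Introduction}

\subsection{Matchgates on Larger Domains}

Valiant \cite{V02} found a continuous family of two-qubit gates whose circuits on a line can be evaluated by counting perfect matchings in a planar graph. These matchgates were soon identified with free fermions \cite{Knill,TD}. Holographic algorithms \cite{V08} carry them to problems on domain size $k$ through a basis, which encodes each of the $k$ values in $\ell$ Boolean wires.

This transports a known algorithm to a larger domain. A more basic question is whether a larger domain has algorithms of its own. There are reasons to suspect that it might. Exchange gates on $k\ge3$ values have solvable sectors that are invisible in the standard basis \cite{MLH}, and there are solvable chains whose particles are neither fermions nor bosons \cite{WH}. More generally, gates that generate a Lie algebra of polynomial dimension are candidates for efficient simulation \cite{SBOK,BSK}. One could imagine a family for each $k$, or families of cubic or intermediate growth, unrelated to matchgates.

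\subsection{Collapse and Classification Theorems}

Cai and Lu \cite{CL} showed that one wire suffices on domain size 2, and Cai and Fu \cite{CF14} treated domain sizes 3 and 4. Chen \cite{Chen} proved that $\lfloor\log_2k\rfloor$ wires suffice for every $k$ when some signature has full rank, and Xia \cite{Xia} proved related collapse theorems. Liu and Meng \cite{LMa} showed that without such a hypothesis no bound in terms of $k$ exists. All of these results start from signatures already known to be matchgates in some basis.

Results in the other direction show that tractability forces matchgates. Matchgates account for all the tractability that planarity adds to Boolean $\#$CSP \cite{CF22} and to graph homomorphisms with nonnegative weights \cite{CT,LMb}. For unitary circuits, various gates are known to make matchgates universal \cite{JM,BG,OZ}. Kempe, Bacon, DiVincenzo and Whaley \cite{KBDW} observed that a Lie algebra of polynomial dimension rules out universality under any encoding. Wiersema, K\"okc\"u, Kemper and Bakalov \cite{WKKB} listed the Lie algebras of qubit chains generated by two-site Pauli strings, and found only linear, quadratic and exponential growth. General sets of Pauli strings are classified in \cite{ACEB,GHZ}. These classifications rely on the combinatorics of Pauli strings. We know of none that allows arbitrary generators on an arbitrary domain.

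\subsection{Our Results and Techniques}

A \emph{gate family} is a connected group of unitary gates on two adjacent sites. A \emph{vacuum} is a periodic product state that lies in a single irreducible sector on every segment of the line. For example, a nondegenerate eigenvector of any Hamiltonian assembled from the generators on a finite segment, repeated periodically, is a vacuum.

\begin{thm}[Main Theorem -- informal]\label{thm:main}
For every gate family on every domain size, and every vacuum, exactly one of the following holds in the sector of the vacuum.
\begin{itemize}
\item[(M)] After a change of basis, every gate is, up to a phase, a matchgate on a bounded number of neighboring wires.
\item[(U)] The gates simulate arbitrary quantum circuits on encoded qubits with constant overhead.
\end{itemize}
\end{thm}

The two cases are separated both computationally and algebraically.

\begin{thm}[Dichotomy -- informal]\label{thm:dich}
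Expectation values of local observables are computable exactly in polynomial time in case (M). In case (U) they are $\#\mathsf P$-hard to compute and $\mathsf{BQP}$-hard to approximate.
\end{thm}

\begin{thm}[Growth Gap -- informal]\label{thm:gap}
The Lie algebra generated on $n$ sites has dimension $O(n)$ or $\Theta(n^2)$ in case (M), and $2^{\Theta(n)}$ in case (U).
\end{thm}

In this setting the necessary condition of \cite{KBDW} is therefore sufficient: any growth faster than quadratic implies universality. If the only conservation laws come from an on-site symmetry group, the gap holds on the whole state space (Corollary~\ref{cor:sym}). The information-theoretic count behind basis collapse also reappears. The part of the Lie algebra that propagates along the line has rank at most $\log_2k$ per site (Proposition~\ref{prop:rank}).

The proof starts from the fact that a two-site Hamiltonian has at most $k^2$ eigenvalues. Consider a large simple factor of the Lie algebra, necessarily $\fsl_N$, $\fso_N$ or $\fsp_N$. We show that one of two things must hold. Either every generator has bounded rank on the defining module $\C^N$, up to a scalar, or the factor acts on the state space only through tensors of bounded degree. We call factors of the second kind \emph{thin}.

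If a thin factor exists, we choose one of least degree. Minimality controls how it sits inside all longer segments. A pigeonhole argument then places disjoint translates of it inside common larger factors, where we can write down entangling gates. If no thin factor exists, the defining modules stabilize as the segment grows. Their limit is a one-particle space on which the gates are banded and periodic, and second quantization turns the gates into matchgates.

Bounding a highest weight by counting eigenvalues along a root string is an idea of Freedman, Larsen and Wang \cite{FLW} and Larsen, Rowell and Wang \cite{LRW}. The stabilization arguments are modeled on the theory of diagonal and finitary Lie algebras \cite{BZ,Bar}. The algorithm evolves the observable inside the Lie algebra, as in \cite{SBOK,JM}. Beyond textbook facts, the proofs use only the cited facts stated where they are needed.

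The theorem concerns circuits with gates from a connected group. It does not cover arbitrary planar networks, or discrete gate sets such as the Clifford group. The change of basis in (M) acts on a whole segment, and we do not claim that it is a tensor power. Some restriction to a sector is necessary for the gap (Remark~\ref{rem:walls}).

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:eig} derives the consequences of the eigenvalue bound. Section~\ref{sec:univ} shows that a thin factor gives universality. Section~\ref{sec:rigid} determines the Lie algebra when there is no thin factor, and Section~\ref{sec:mg} reduces that case to matchgates. Section~\ref{sec:final} completes the proofs of Theorems~\ref{thm:main}--\ref{thm:gap}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background}

Let $k\ge2$ and $H=\C^k$. Sites are integers, and \emph{bond} $x$ is the pair $\{x,x+1\}$. Intervals of sites are finite and have at least two sites.

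\begin{defn}
A \emph{gate family} is a connected Lie subgroup $\K\subset \mathrm U(H\otimes H)$. Its complexified Lie algebra is $\h$, and $\h_x$ is the copy of $\h$ acting on bond $x$. A \emph{circuit} on an interval $J$ is a product of gates from $\K$ applied to bonds in $J$.
\end{defn}

\begin{defn}
For a unit vector $\xi\in H$, let $W_J$ be the span of the vectors $C\xi^{\otimes J}$, where $C$ ranges over circuits on $J$. We call $\xi$ a \emph{vacuum} if every $W_J$ is irreducible under these circuits.
\end{defn}

Gates of longer range and vacua of period $L$ reduce to these definitions by grouping sites into blocks. The new family consists of the circuits on two adjacent blocks.

\begin{lem}\label{lem:vac}
Let $\xi\in H^{\otimes L}$. If $|\xi\rangle\langle\xi|$ lies in the associative algebra generated by the gates on $L$ sites, then $\xi$ is a vacuum of period $L$.
\end{lem}
\begin{proof}
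The projector onto $\xi^{\otimes m}$ lies in the algebra generated on $mL$ sites. Decompose the module generated by $\xi^{\otimes m}$ into orthogonal irreducible summands. One of them is not orthogonal to $\xi^{\otimes m}$. It then contains $\xi^{\otimes m}$, and so is the whole module.
\end{proof}

Fix $\K$ and a vacuum $\xi$. Padding with copies of $\xi$ gives $W_I\subset W_J$ for $I\subset J$, and we put $W=\bigcup_JW_J$. If $I_1,\dots,I_m\subset J$ are disjoint, then $W_{I_1}\otimes\dots\otimes W_{I_m}$, suitably padded, lies in $W_J$.

Let $\g_J$ be the Lie algebra of operators \emph{on $W$} generated by the $\h_x$ for bonds $x$ in $J$, and let $\g=\bigcup_J\g_J$. Each $\g_J$ is finite-dimensional and closed under the adjoint $\dagger$, hence reductive. As a $\g_J$-module, $W$ is a direct sum of irreducible modules that occur in $H^{\otimes J}$. The whole setting is invariant under translation, which we write additively.

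On a line of Boolean wires, let $\gamma_1,\gamma_2,\dots$ be the Jordan--Wigner Majorana operators, two per wire. A \emph{quadratic Hamiltonian} is a Hermitian linear combination of the products $\gamma_a\gamma_b$. If it involves only the operators of some consecutive wires, then its exponential acts only on those wires. This exponential is, up to a phase, a product of nearest-neighbor matchgates, and hence the standard signature of a planar matchgate \cite{V02,Knill,JM}.

\subsection{Factors}

\begin{defn}
A \emph{factor} of $\g_J$ is a simple ideal $\ft$, with projection $\pi_\ft:\g_J\to\ft$. It is \emph{active} if it acts nontrivially on $W_J$. Its \emph{support} is the set of bonds $x$ in $J$ with $\pi_\ft(\h_x)\ne0$. If $I\subset J$ and $\s$ is a factor of $\g_I$, then $\ft$ is \emph{above} $\s$ if $\pi_\ft(\s)\ne0$.
\end{defn}

Since $W_J$ is irreducible, it is a tensor product $\bigotimes_\ft W_\ft$ of irreducible modules of the factors, and the center acts by scalars.

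\begin{lem}\label{lem:factors}
\begin{itemize}
\item[(a)] The relation ``above'' is transitive. If $\ft$ is above $\s$, its rank is at least that of $\s$, and its support contains that of $\s$.
\item[(b)] The support of a factor consists of consecutive bonds. If there are $r$ of them, the factor has rank less than $k^{r+1}$ and dimension at most $k^{2r+2}$.
\item[(c)] For every factor $\s$ and all large $J$, some active factor of $\g_J$ is above $\s$.
\item[(d)] Fewer than $k^2$ active factors of $\g_J$ have a given bond in their support.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $\fu$ be above $\ft$, and $\ft$ above $\s$. The images in $\fu$ of the factors of $\g_J$ commute and are simple or zero, so their sum is direct. Hence a nonzero element of $\s$ has nonzero image in $\fu$. Next, $\pi_\ft$ is injective on $\s$, which gives the claim on ranks. Its kernel in $\g_I$ is an ideal not containing $\s$, so it contains no $X$ with $\pi_\s(X)\neq 0$. This gives the claim on supports.

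(b) Generators on nonadjacent bonds commute. A gap in the support would therefore split the factor into two nonzero commuting ideals. The factor is a quotient of the Lie algebra generated on its $r+1$ sites, which gives the bounds.

(c) The algebra $\s$ acts nontrivially on $W$, hence on $W_J$ for large $J$.

(d) Suppose $r$ active factors contain bond $x$. A generic Hermitian $h\in\h_x$ has nonzero projection to all of them. It is then nonscalar on $r$ tensor factors of $W_J$, so it has at least $r+1$ eigenvalues. But $h$ has at most $k^2$ eigenvalues.
\end{proof}

\subsection{Large and Thin Factors}

For a simple Lie algebra $\s$, let $U_\s$ be a nontrivial irreducible module of least Dynkin index, that is, with the smallest trace form. If $\s$ has rank greater than 8, it is $\fsl_N$, $\fso_N$ or $\fsp_N$, and the only such modules are the defining module $\C^N$ and its dual \cite{Dyn}. We use standard facts on these algebras \cite{FH}. All modules are unitary, and all embeddings respect $\dagger$.

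Fix an integer $q\ge k^2$ and put $D=8q$. Call a factor \emph{large} if its rank is at least $k^{2^q+1}$. This number exceeds $8D$, and by Lemma~\ref{lem:factors}(b) the support of a large factor has at least $2^q$ bonds.

In each large factor $\s$ fix a copy of $\fgl_4$ under which
\[
U_\s\cong(\C^4)^{\oplus D}\oplus(\C^{4*})^{\oplus D}\oplus(\text{trivial summands}).
\]
Let $\eta_\s\in\s$ be the image of the matrix unit $|0\rangle\langle0|\in\fgl_4$. On $U_\s$ its nonzero eigenvalues are $+1$ and $-1$, each with multiplicity $D$.

Write $V_\lambda$ for the irreducible module with highest weight $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ in standard coordinates, and write $e_i$ for the coordinate functionals. Define numbers $\mu_i$ and roots $\alpha_i$ as follows.
\[
\begin{array}{lll}
\fsl_N:&\mu_i=\lambda_i-\lambda_{N+1-i},&\alpha_i=e_i-e_{N+1-i}\quad(i\le D),\\
\fso_N,\ \fsp_N:&\mu_i=\lambda_i,&\alpha_i=e_{2i-1}+e_{2i}\quad(i\le D/2).
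\end{array}
\]
The $\alpha_i$ give commuting copies of $\fsl_2$, and $\eta_\s$ is conjugate to $\sum_i\alpha_i^\vee$. So on any module the spectrum of $\eta_\s$ is integral and symmetric about zero. Its largest eigenvalue on $V_\lambda$ is
\[
p(\lambda)=\mu_1+\dots+\mu_D=\sum_i\langle\lambda,\alpha_i^\vee\rangle .
\]
The $\mu_i$ are nonincreasing nonnegative half-integers. If $\mu_D=0$, then $V_\lambda$ embeds in a tensor product of $p(\lambda)$ modules, each equal to $U_\s$ or $U_\s^*$. In particular this holds when $p(\lambda)<q$.

\begin{defn}
The \emph{degree} $p(\s)$ of a large factor is the largest eigenvalue of $\eta_\s$ on $W$. A factor is \emph{thin} if it is large and $p(\s)<q$.
\end{defn}

\section{The Eigenvalue Bound and Consequences}\label{sec:eig}

\subsection{Bounded Rank or Bounded Degree}

\begin{lem}\label{lem:rank}
Let $\s$ be a factor of $\g_I$.
\begin{itemize}
\item[(a)] If $V_\lambda$ is an $\s$-submodule of $W$ and $\theta$ is the highest root, then $\langle\lambda,\theta^\vee\rangle<k^2$. For large $\s$ this gives $\mu_1<k^2$.
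\item[(b)] If $\s$ is large and not thin, then for every bond $x$ in $I$ and every Hermitian $h\in\h_x$, the element $\pi_\s(h)$ acts on $U_\s$ as a scalar plus an operator of rank less than $2D$.
\end{itemize}
\end{lem}
\begin{proof}
Let $h\in\h_x$ be Hermitian with $y=\pi_\s(h)\ne0$. The module $V_\lambda$ is a tensor factor of an irreducible $\g_I$-submodule of $W$. Fixing an eigenvector in the other tensor factor shows that $y$ has at most $k^2$ eigenvalues on $V_\lambda$. Choose the Cartan subalgebra and chamber so that $y$ is dominant.

(a) We have $\theta(y)>0$. The weights $\lambda-j\theta$ for $0\le j\le\langle\lambda,\theta^\vee\rangle$ occur in $V_\lambda$ and take distinct values on $y$.

(b) The numbers $\alpha_i(y)$ are nonnegative and nonincreasing. Suppose the last one vanishes. For $\fsl_N$, the $D$-th largest and $D$-th smallest eigenvalues of $y$ on $U_\s$ then agree. For $\fso_N$ and $\fsp_N$, the $(D-1)$-th largest eigenvalue is zero. In both cases $y$ has the stated form.

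Otherwise all $\alpha_i(y)$ are positive. The commuting copies of $\fsl_2$ produce all weights $\lambda-\sum_ij_i\alpha_i$ with $0\le j_i\le\langle\lambda,\alpha_i^\vee\rangle$. Raising the $j_i$ one step at a time gives $p(\lambda)+1$ distinct eigenvalues of $y$. So $p(\lambda)<k^2\le q$ for every $V_\lambda\subset W$, and $\s$ is thin.
\end{proof}

\subsection{Monotonicity of the Degree}

\begin{lem}\label{lem:mono}
Let $\s$ be thin and let $\ft$ be above $\s$.
\begin{itemize}
\item[(a)] On each $\ft$-submodule $V_\lambda\subset W$, the largest eigenvalue of $\pi_\ft(\eta_\s)$ lies between $p(\lambda)$ and $p(\s)$. Hence $\ft$ is thin and $p(\ft)\le p(\s)$.
\item[(b)] If $p(\ft)=p(\s)$, then as an $\s$-module $U_\ft$ is a sum of copies of $U_\s$, $U_\s^*$ and the trivial module.
\end{itemize}
\end{lem}
\begin{proof}
Let $a_1\ge a_2\ge\cdots$ be the eigenvalues of $\pi_\ft(\eta_\s)$ on $U_\ft$. We first show that $a_{2q}\ge1$. There are at least $D/2=4q$ commuting copies of $\fsl_2$ in $\s$ whose coroots sum to $\eta_\s$, and each acts nontrivially on $U_\ft$. Decompose $U_\ft$ under their direct sum. Consider an irreducible summand on which exactly $j\ge1$ of them act nontrivially. Its highest vector has a positive eigenvalue. If $j\ge3$, so do the $j$ vectors obtained from it by lowering once. So the summand has at least $j/2$ positive eigenvalues, counted with multiplicity. Summing gives at least $2q$ in all.

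Let $M$ be the largest eigenvalue of $\pi_\ft(\eta_\s)$ on $V_\lambda$. The other components of $\eta_\s$ act on other tensor factors with symmetric spectra, so $M\le p(\s)<q$. Pairing $\lambda$ with the dominant conjugate of $\pi_\ft(\eta_\s)$ gives
\[
M\ \ge\ \sum_{i\le2q}a_i\mu_i\ \ge\ \sum_{i\le2q}\mu_i+(a_1-1)\mu_1 .
\]
(In even orthogonal type the last term of the pairing can be negative, but the last two together are nonnegative.) Since $M<q$, we get $\mu_{2q}=0$. Therefore
\[
p(\s)\ge M\ge p(\lambda)+(a_1-1)\mu_1,
\]
which proves (a).

For (b), choose $\lambda$ with $p(\lambda)=p(\ft)$. Then $\mu_1>0$, so $a_1=1$. Every $\s$-constituent $V_\nu$ of $U_\ft$ thus has $p(\nu)\le1$, and is $U_\s$, $U_\s^*$ or trivial.
\end{proof}

\section{Thin Factors and Universality}\label{sec:univ}

We encode registers $\C^4$, each holding two qubits, and apply real orthogonal gates to adjacent registers. Let $|0^m\rangle$ be the state in which all $m$ registers hold $0$.

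\begin{thm}[Case (U) -- formal]\label{thm:U}
Suppose that for some $q$ there is a thin factor. Then there are integers $b\ge2$ and $p\ge1$, a unit vector $\zeta\in W_{[1,b]}$, a Hermitian $\eta\in\g_{[1,b]}$, and for each $O\in\mathrm{SO}(16)$ a circuit $\widehat O$ on $2b$ sites, with the following property.

Let $C$ be a circuit of such gates $O$ on $m\ge2$ registers. Form $\widehat C$ by replacing each register by a block of $b$ sites and each $O$ by $\widehat O$. Let $\eta_j$ be the copy of $\eta$ on block $j$. Then
\begin{align}
\widehat C\,\zeta^{\otimes m}&=\Phi_m\big((C|0^m\rangle)^{\otimes p}\big),\label{eq:state}\\
\langle\zeta^{\otimes m}|\widehat C^\dagger\eta_j\widehat C|\zeta^{\otimes m}\rangle&=p\cdot\Pr[\text{register $j$ of $C|0^m\rangle$ is measured as }0].\label{eq:read}
\end{align}
Here $\Phi_m$ is a linear isometry, independent of $C$, defined on the span of the vectors $(C|0^m\rangle)^{\otimes p}$.
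\end{thm}

Let $p$ be the least degree of a thin factor, and call the thin factors of degree $p$ \emph{minimal}. By Lemma~\ref{lem:mono}, every factor $\ft$ above a minimal factor $\s$ is minimal, and $U_\ft$ is a sum of copies of $U_\s$, $U_\s^*$ and the trivial module. In particular $\eta_\s$ has eigenvalues in $\{0,\pm1\}$ on $U_\ft$. Let $\T_J(\s)$ denote the set of active factors of $\g_J$ above $\s$.

\subsection{Linking Translates}

\begin{lem}\label{lem:particles}
Let $\s$ be a minimal factor of $\g_I$, and let $I\subset K\subset J$. Suppose $0\ne v\in W_J$ satisfies $\eta_\s v=pv$ and is annihilated by the inactive factors of $\g_K$. Put $\eta'=\sum_{\ft\in\T_K(\s)}\pi_\ft(\eta_\s)$.
\begin{itemize}
\item[(a)] There is an isometric embedding of $\g_J$-modules
\[
W_J\subset U_1\otimes\dots\otimes U_p\otimes Z,
\]
depending only on the set $\T_J(\s)$. Each $U_i$ is $U_\fu$ or $U_\fu^*$ for some $\fu\in\T_J(\s)$, every such $\fu$ occurs, and $Z$ carries the other factors and the center.
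\item[(b)] The vector $v$ lies in $U_1'\otimes\dots\otimes U_p'\otimes Z$, where $U_i'\subset U_i$ is the subspace on which $\eta_\s$ and $\eta'$ both equal $1$.
\item[(c)] Every member of $\T_J(\s)$ is above a member of $\T_K(\s)$.
\end{itemize}
\end{lem}
\begin{proof}
For $\fu\in\T_J(\s)$ let $W_\fu=V_\lambda$. Since $\fu$ is thin, $W_\fu$ embeds in a product of $p(\lambda)\ge1$ copies of $U_\fu$ or $U_\fu^*$. The largest eigenvalue of $\eta_\s$ on $W_\fu$ is therefore at most $p(\lambda)$, and by Lemma~\ref{lem:mono}(a) it equals $p(\lambda)$. The largest eigenvalue of $\eta_\s$ on $W_J$ is $p$, so these numbers sum to $p$. This proves (a).

The hypothesis on $v$ gives $\eta'v=pv$. By transitivity, $\eta'$ acts trivially on $Z$. On each irreducible $\g_K$-constituent of $U_i$, the components $\pi_\ft(\eta_\s)$ act on separate tensor factors with symmetric spectra. So $\eta'$, like $\eta_\s$, has no eigenvalue above $1$ on $U_i$. A total of $p$ then forces the eigenvalue $1$ in each of the $p$ slots, which is (b). In particular $\eta'$ is nonzero on every $U_i$, which is (c).
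\end{proof}

\begin{lem}\label{lem:link}
There are a minimal factor $\s$ of some $\g_I$ and an interval $B\supset I$ of $b$ sites such that $\eta_\s$ has the eigenvalue $p$ on $W_B$, and
\[
\T_J(\s)=\T_J(\s+b)\qquad\text{whenever } J\supset B\cup(B+b).
\]
\end{lem}
\begin{proof}
Take a minimal factor $\s_0$ of $\g_{I_0}$, and an interval $J_0\supset I_0$ such that $\eta_{\s_0}$ has the eigenvalue $p$ on $W_{J_0}$. Let $K$ contain $J_0+x$ for all $0\le x<2^q$. The supports of the translates $\s_0+x$ have a bond in common. By Lemma~\ref{lem:factors}(a,d), the $2^q$ sets $\T_K(\s_0+x)$ are subsets of one set of fewer than $q$ factors. Two of them coincide, say $\T_K(\s)=\T_K(\s+a)$ with $a>0$.

Let $J\supset K$. Apply Lemma~\ref{lem:particles}(c) to an eigenvector of $\eta_\s$ in $W_K$ with eigenvalue $p$. Every member of $\T_J(\s)$ is above a member of $\T_K(\s)=\T_K(\s+a)$, and hence is above $\s+a$. By symmetry, $\T_J(\s)=\T_J(\s+a)$.

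Finally let $b\ge|K|$ be a multiple of $a$, and let $B$ be the interval of $b$ sites starting at the left end of $K$. Then $B\cup(B+b)$ contains $K+ia$ for $0\le i\le b/a$. Translating the last equality and chaining gives the claim.
\end{proof}

\subsection{The Encoded Gates}

\begin{proof}[Proof of Theorem~\ref{thm:U}]
Take $\s$ and $B$ from Lemma~\ref{lem:link}, translated so that $B=[1,b]$. Let $\eta=\eta_\s$, and let $\zeta\in W_B$ be a unit eigenvector with eigenvalue $p$. Let $B_j$ be the $j$-th block and $\s_j$ the corresponding translate of $\s$. Each $\s_j$ contains its copy of $\fgl_4$, and thus a copy of $\fso_4$. Put $K_j=B_j\cup B_{j+1}$.

\emph{The gates.} Let $X$ be a real antisymmetric $16\times16$ matrix and let $Y$ be any module of $\fso_4\oplus\fso_4$. Define $X_Y$ to act as $X\otimes1$ on the isotypic component $(\C^4\otimes\C^4)\otimes(\text{multiplicity space})$, and as zero on the other components. This construction commutes with module maps and with tensoring by trivial modules. Since $X$ is antisymmetric, $X_{Y^*}=-(X_Y)^{\mathsf T}$. Consequently $X_Y$ is traceless and preserves every invariant bilinear form on $Y$.

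Apply this with the copies of $\fso_4$ in $\s_j$ and $\s_{j+1}$, and with $Y=U_\ft$ for $\ft\in\T_{K_j}(\s_j)=\T_{K_j}(\s_{j+1})$. The operator $X_{U_\ft}$ is then an element of $\ft$. Let $E_j(X)\in\g_{K_j}$ be the sum of these elements over all such $\ft$. It is anti-Hermitian, so $\exp E_j(X)$ lies in the connected group generated by the gates on $K_j$. It is therefore the action on $W$ of a finite circuit. For $O=\exp X$, let $\widehat O$ be this circuit.

\emph{The code space.} Let $J=B_1\cup\dots\cup B_m$. The sets $\T_J(\s_j)$ are all equal, so Lemma~\ref{lem:particles}(a) gives a single embedding $W_J\subset U_1\otimes\dots\otimes U_p\otimes Z$. All $\eta_j$ and $E_j(X)$ act trivially on $Z$.

Fix $i$. For $j<m$, let $Y_j\subset U_i$ be the sum of the irreducible $\g_{K_j}$-submodules $Y$ on which some $\ft\in\T_{K_j}(\s_j)$ acts nontrivially. Consider such a $Y$. By minimality, $\ft$ acts on it through $U_\ft$ or $U_\ft^*$. No second factor above $\s_j$ or $\s_{j+1}$ can act nontrivially on $Y$. Indeed $\ft$ is above both, so a second factor would give $\eta_j$ or $\eta_{j+1}$ an eigenvalue of at least $2$ on $U_i$. Hence $E_j(X)$ acts on $Y$ as $X_Y$, and so it acts on $Y_j$ as $X_{Y_j}$.

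Let $G_i\subset U_i$ be the intersection of all the $Y_j$ with the $\C^4$-isotypic components of all $m$ copies of $\fgl_4$. Each $Y_j$ is a sum of isotypic components of $\g_{K_j}$. Each copy of $\fgl_4$ either lies in $\g_{K_j}$ or commutes with it. So $G_i$ is invariant under all these copies, and
\[
G_i\cong(\C^4)^{\otimes m}\otimes M_i
\]
for some multiplicity space $M_i$. On $G_i$, the element $E_j(X)$ acts as $X$ on registers $j,j+1$, and $\eta_j$ acts as $|0\rangle\langle0|$ on register $j$.

\emph{The initial state.} The vector $\zeta^{\otimes m}$ has $\eta_j$-eigenvalue $p$ for every $j$. It is annihilated by the inactive factors of $\g_{K_j}$, because $\zeta\otimes\zeta\in W_{K_j}$. By Lemma~\ref{lem:particles}(b), in each slot it lies in every $Y_j$ and in the $1$-eigenspace of every $\eta_j$. Under each copy of $\fgl_4$, the module $U_i$ is a sum of copies of $\C^4$, $\C^{4*}$ and the trivial module. So this eigenspace lies in the $\C^4$-isotypic component. Thus
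\[
\zeta^{\otimes m}=|0^m\rangle^{\otimes p}\otimes z
\]
for some unit vector $z\in M_1\otimes\dots\otimes M_p\otimes Z$. The circuit $\widehat C$ acts as $C$ in each slot and fixes $z$, which gives \eqref{eq:state}. The observable $\eta_j$ is the sum of its actions in the $p$ slots, which gives \eqref{eq:read}.
\end{proof}

\section{Rigidity Without Thin Factors}\label{sec:rigid}

In this section and the next, we assume that there is no thin factor for any $q$. We take $q=k^2$ unless stated otherwise. A \emph{finitary} operator on an inner product space $U$ is a finite sum of operators $uv^\dagger$ with $u,v\in U$. The support of an ideal of $\g$ is the set of bonds $x$ for which $\h_x$ does not commute with it.

\begin{thm}[Rigidity]\label{thm:rigid}
The algebra $[\g,\g]$ is a direct sum of simple ideals of $\g$, and fewer than $k^2$ of them have a given bond in their support. Each such ideal $\fj$ is of one of two kinds.
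\begin{itemize}
\item \emph{Short:} its support has fewer than $k^2$ bonds, and $\dim\fj\le k^{2k^2}$.
\item \emph{Extended:} its support is all of $\Z$.
\end{itemize}
For each extended $\fj$ there are an inner product space $U$ and a $\dagger$-preserving homomorphism $\sigma$ from $\g$ to the finitary operators on $U$, with the following properties. Let $N_x$ be the span of the ranges of the operators in $\sigma(\h_x)$.
\begin{itemize}
\item[(i)] The map $\sigma$ kills the other simple ideals. It identifies $\fj$ with all traceless finitary operators, or with all finitary operators that are skew for a nondegenerate symmetric or alternating form.
\item[(ii)] The $N_x$ span $U$ and have dimension at most $16k^6$. For some $c$, we have $N_x\perp N_y$ whenever $|x-y|\ge c$.
\item[(iii)] For some $P\ge1$, translation by $P$ is implemented through $\sigma$ by a unitary operator on $U$, which preserves the form if there is one.
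\end{itemize}
\end{thm}

\begin{proof}
\emph{Step 1: the factors stabilize.} Fix a factor $\s$ of $\g_I$ and a coroot $A\in\s$. For $J\supset I$ define the positive integer
\[
\iota(J)=\sum_{\ft}\tr_{U_\ft}\big(\pi_\ft(A)^2\big),
\]
summed over the factors of $\g_J$. Let $J\subset J'$ and let $\fu$ be a factor of $\g_{J'}$. Distinct simple ideals are orthogonal for any trace form, and $U_\ft$ has least index. Hence
\begin{equation}\label{eq:index}
\tr_{U_\fu}(A^2)=\sum_{\ft:\ \fu\text{ above }\ft}\tr_{U_\fu}\big(\pi_\ft(A)^2\big)\ \ge\sum_{\ft:\ \fu\text{ above }\ft}\tr_{U_\ft}\big(\pi_\ft(A)^2\big).
\end{equation}
Every $\ft$ has a factor above it, so $\iota(J')\ge\iota(J)$. Equality means that each $\ft$ above $\s$ has exactly one factor $\fu$ above it, and that $U_\fu$ is one $\ft$-module of least index plus trivial summands.

We claim that $\iota$ is bounded. For large $J'$, every $\ft$ has an active factor above it. So by \eqref{eq:index}, $\iota(J)$ is at most the sum of $\tr_{U_\fu}(A^2)$ over the active $\fu$ above $\s$. There are fewer than $k^2$ of these. If $\fu$ is not large, then $\dim U_\fu$ is bounded. If $\fu$ is large, note that $A$ is a combination of iterated commutators of generators in $I$. Scalars drop out of commutators, so by Lemma~\ref{lem:rank}(b) the rank of $A$ on $U_\fu$ is at most $2Dk^4|I|$. In both cases $A$ has bounded rank. By the representation theory of $\fsl_2$ its eigenvalues are then bounded too. This proves the claim.

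So $\iota$ is eventually constant. For large $J_0$, each factor $\ft$ of $\g_{J_0}$ above $\s$ therefore has a unique factor $\ft_J$ above it in every larger $\g_J$. Call such factors \emph{stable}. Uniqueness gives $\ft_J\subset\ft_{J'}$ for $J\subset J'$, so $\fj=\bigcup_J\ft_J$ is a simple ideal of $\g$. Since $\s$ lies in the sum of the factors above it, these ideals span $[\g,\g]$. Distinct simple ideals commute, so the sum is direct.

\emph{Step 2: supports.} For large $J$ the factor $\ft_J$ is active. By Lemma~\ref{lem:factors}(d), fewer than $k^2$ of the ideals contain a given bond. The support of $\fj$ is the union of the supports of the $\ft_J$, so it has no gaps. If it has fewer than $k^2$ bonds, then $\fj$ is short by Lemma~\ref{lem:factors}(b). Otherwise $k^2$ consecutive translates of $\fj$ share a bond, so two of them coincide. Then $\fj$ is invariant under a nonzero translation, and its support is $\Z$. Such an ideal is infinite-dimensional, since a finite-dimensional one lies in some $\g_J$ and commutes with distant generators.

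\emph{Step 3: the one-particle space.} Let $\fj$ be extended, and consider only $J$ for which $\ft_J$ is large. By Step 1 we may choose $U_J$ to be the defining module of $\ft_J$ or its dual, in such a way that
\[
U_{J'}=U_J\oplus(\text{trivial $\ft_J$-module})\qquad(J\subset J').
\]
An invariant form on $U_{J'}$ restricts to a nondegenerate one on $U_J$. So the type of $\ft_J$ is eventually constant, and $\fj$ acts on $U=\bigcup_JU_J$ as described in (i).

Let $h\in\h_x$ be Hermitian. By Lemma~\ref{lem:rank}(b), $\pi_{\ft_J}(h)$ differs by a scalar from an operator $\sigma_J(h)$ on $U_J$ of rank less than $2D$. For $J\subset J'$, the difference $\sigma_{J'}(h)-\sigma_J(h)$ commutes with $\ft_J$. It therefore preserves $U_J$ and is scalar there. That scalar is zero, since the rank is less than $4D<\dim U_J$. So the operators $\sigma_J(h)$ extend one another. Their ranks are bounded, so they stabilize to a finitary operator $\sigma(h)$, which induces the same derivation of $\fj$ as $h$.

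A finitary operator commuting with $\fj$ is zero. Hence every element of $\g$ induces the same derivation as exactly one finitary operator. This defines the homomorphism $\sigma$ and proves (i). If there is a form, then the spectrum of $\pi_{\ft_J}(h)$ is symmetric. The scalar above is then zero, and all of $\sigma(\g)$ is skew.

\emph{Step 4: periodicity and locality.} Some translation preserves $\fj$. Twisting $U$ by it gives a module that is again a union of defining modules or their duals, so it is isomorphic to $U$ or $U^*$. After doubling the translation it is isomorphic to $U$. The isomorphism can be scaled to be unitary and to preserve the form. By the uniqueness in Step 3 it intertwines $\sigma$ on all of $\g$. This proves (iii).

The $N_x$ span $U$ because the $\h_x$ generate $\g$. Also $\dim N_x\le2Dk^4=16k^6$. Choose $J$ with $N_x\subset U_J$. If bond $y$ is disjoint from $J$, then $\sigma(\h_y)$ commutes with $\ft_J$. As before it vanishes on $U_J$, and since it is closed under $\dagger$, we get $N_y\perp N_x$. Periodicity makes the required distance uniform. This proves (ii).
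\end{proof}

There are fewer than $k^2$ extended ideals, so we may take $c$ and $P$ common to all of them. When there is a form, write it as $(u,v)\mapsto\bar u^\dagger v$ with $u\mapsto\bar u$ antiunitary. Each $N_x$ is invariant under this conjugation.

\section{Reducing to Matchgates}\label{sec:mg}

\subsection{The Change of Basis}

\begin{thm}[Case (M) -- formal]\label{thm:M}
There are integers $\ell,c,P$, with $\ell$ bounded by a function of $k$ alone, such that the following holds. Place $\ell$ Boolean wires at each site. To each Hermitian $h\in\h_x$ one can assign a quadratic Hamiltonian $\widetilde h$ on the wires within distance $c$ of $x$. The assignment is linear and commutes with translation by $P$. For every interval $J$ there is an isometry $M_J$, from $W_J$ to the state space of the wires within distance $c$ of $J$, such that
\[
M_J\,e^{ih}=e^{i\vartheta}\,e^{i\widetilde h}\,M_J
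\]
for every such $h$ on a bond in $J$. The real number $\vartheta$ may depend on $h$ and $J$.
\end{thm}

\begin{proof}
\emph{Wires for an extended ideal.} In the Hilbert space completion of $U$, let $F_x$ be the closed span of the $N_y$ with $y\le x$. Put $V_x=F_x\ominus F_{x-1}$. Then $\dim V_x\le\dim N_x$, and Theorem~\ref{thm:rigid}(ii) gives
\[
N_x\subset F_x\ominus F_{x-c}=V_{x-c+1}\oplus\dots\oplus V_x .
\]
Choose orthonormal bases of the $V_x$ periodically, and choose them real if the form is symmetric. The matrix of $\sigma(h)$, for $h\in\h_x$, is supported on the $c$ spaces displayed.

For large $J'$ let $V_\lambda$ be the tensor factor of $W_{J'}$ belonging to $\ft_{J'}$. Put $\varepsilon=1$ if $\fj$ is orthogonal and $\lambda$ is not integral, and put $\varepsilon=0$ otherwise. This does not depend on $J'$. To see this in the orthogonal case, fix $A\in\fj$ with eigenvalues $1,-1,0,0,\dots$ on $U$. Then $e^{2\pi iA}$ acts as $(-1)^\varepsilon$ on each of the nested spaces $W_{J'}$.

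By Lemma~\ref{lem:rank}(a), $\lambda$ is a sum of fewer than $k^2$ highest weights occurring in exterior powers, together with one spin weight if $\varepsilon=1$. Therefore
\begin{equation}\label{eq:fock}
V_\lambda\subset\Big(\bigwedge U_{J'}\Big)^{\otimes k^2}\otimes\Delta(U_{J'})^{\otimes\varepsilon},
\end{equation}
where $\Delta$ is the full spinor module.

Accordingly, give each basis vector of $V_x$ a set of $k^2$ fermionic modes at site $x$, and one further Majorana operator if $\varepsilon=1$. Let $\fj$ contribute to $\widetilde h$ the second quantization $\sum\sigma(h)_{ab}f_a^\dagger f_b$ in each of the $k^2$ copies, where the $f_a$ are annihilation operators. If $\varepsilon=1$, it also contributes $\frac14\sum\sigma(h)_{ab}\gamma_a\gamma_b$.

\emph{Wires for a short ideal.} A short ideal $\fj$ is a factor of every large $\g_{J'}$. The nested spaces $W_{J'}$ are isotypic for it, of one fixed irreducible type $U$. By Lemma~\ref{lem:rank}(a) and the bound on $\dim\fj$, the dimension of $U$ is bounded in terms of $k$. Place $\dim U$ modes at the first site of the support of $\fj$. Let $\fj$ contribute the second quantization of the action of $\pi_\fj(h)$ on $U$. Note that $U\subset\bigwedge U$.

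This defines $\widetilde h$ with the required locality and periodicity, after enlarging $c$. The number of wires per site is bounded in terms of $k$.

\emph{The isometry.} Fix $J$, and let $J^+$ be $J$ with one more site at each end. Suppose a factor $\ft$ of $\g_{J'}$, with $J'\supset J^+$, has $\pi_\ft(\h_x)\neq0$ for a bond $x$ in $J$. Since $\ft$ has no center, $\pi_\ft([\h_x,\h_y])\ne0$ for some $y$ with $|x-y|\le1$. So $\ft$ is above a factor of $\g_{J^+}$. For large $J'$ all such $\ft$ are stable. Thus, up to scalars, $\g_J$ acts on $W_{J'}$ through the ideals of Theorem~\ref{thm:rigid}.

For extended ideals, $\sigma$ differs from the projection to $\ft_{J'}$ only by scalars. So after twisting by a character of $\g_J$, the irreducible module $W_J\subset W_{J'}$ occurs in a tensor product. This product has the right-hand side of \eqref{eq:fock} for each extended ideal, and $\bigwedge U$ for each short ideal whose support meets $J$.

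Now fix an extended ideal, and let $N$ be the span of the $N_x$ for bonds $x$ in $J$. As $\g_J$-modules, $U_{J'}$ and the sum of the $V_x$ within distance $c$ of $J$ are both $N$ plus trivial summands. Adding trivial summands does not change the set of irreducible constituents of an exterior algebra or of a full spinor module. The same is then true for tensor products of these. So the twisted module $W_J$ occurs in the fermionic state space of the wires within distance $c$ of $J$. An isometric intertwiner is the required $M_J$, and the character gives $\vartheta$.
\end{proof}

\subsection{Long-Range Elements}

The algorithm needs to express elements of an extended ideal as operators on the original sites. Choose spanning vectors of the $N_x$ periodically.

\begin{lem}\label{lem:mpo}
Let $\fj$ be extended. There is a constant $c'$ with the following property. Suppose $X\in\fj$ is given as a linear combination of operators $uv^\dagger$, where $u,v$ are among the spanning vectors of $N_1,\dots,N_n$. Then $X$ can be rewritten, in polynomially many operations, as a linear combination of $O(n^2)$ elements of $\g_{[1-c',\,n+c']}$. Each of these is the restriction to $W$ of an explicit matrix product operator of bond dimension at most $c'$.
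\end{lem}
\begin{proof}
Put $E(u,v)=uv^\dagger$ in the special linear case, and $E(u,v)=uv^\dagger-\bar v\bar u^\dagger$ otherwise. Then $X$ is a combination of the $E(u,v)$. Let $w_i\in N_{iP'}$ be the translates of one unit vector, where $P'\ge c$ is a multiple of $P$.

Call an element of $\fj$ \emph{local} if it belongs to a fixed finite list, up to translation by multiples of $P'$. We may fix a representation of each local element by an operator on boundedly many sites.

Suppose $u$ and $v$ are at bounded distance. If there is a form, we put $E(u,v)$ in the list. In the special linear case, we put in the list $uv^\dagger-(v^\dagger u)w_iw_i^\dagger$ for a nearby $w_i$, and also $w_iw_i^\dagger-w_{i+1}w_{i+1}^\dagger$. Since $X$ is traceless, the leftover terms $w_iw_i^\dagger$ telescope into elements of the second kind.

Suppose $u$ and $v$ are far apart. If $u,w,v$ lie in spaces $N_x,N_y,N_z$ at pairwise distance at least $c$, then direct multiplication gives
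\[
E(u,v)=[E(u,w),E(w,v)]\qquad\text{for a unit vector } w .
\]
So $E(u,v)$ is an iterated commutator of local elements $E(u,w_i)$, $E(w_i,w_{i\pm1}),\dots,E(w_j,v)$. Commutation with a local element is a linear map on operators that touches boundedly many consecutive sites. Each bond is touched by boundedly many of these maps. The result is therefore a matrix product operator of bounded bond dimension.
\end{proof}

\subsection{The Number of Modes}

For an extended ideal, let $d_\fj(n)$ be $\dim(N_1+\dots+N_n)$ in the special linear case, and half of this number, rounded down, otherwise. Up to an error of one, this is the rank of the part of $\fj$ supported on these spaces.

\begin{prop}\label{prop:rank}
$\sum_\fj d_\fj(n)\le n\log_2k+O(1)$, where the sum is over extended ideals.
\end{prop}

Matchgates on $\ell$ wires per site, with $k=2^\ell$, attain this bound.

\begin{proof}
Fix $\fj$, put $d=d_\fj(n)$, and take $q>k^2d$. No factor is thin for this $q$, so some large $\ft_{J}$ has degree at least $q$. The element $\eta_{\ft_J}$ also serves as $\eta_{\ft_{J'}}$ for $J'\supset J$. So for large $J'$ the tensor factor $V_\lambda$ of $W_{J'}$ belonging to $\ft_{J'}$ has $p(\lambda)\ge q$. Since $\mu_1<k^2$, this forces $\mu_d>0$.

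Take a Cartan subalgebra of the part of $\fj$ supported on $N_1+\dots+N_n$. It has $d$ coordinates. Within the Weyl orbit of $\lambda$, we can choose the $i$-th of them independently to be $\lambda_i$ or $\lambda_{N+1-i}$ in the special linear case, and $\pm\lambda_i$ otherwise. This gives at least $2^{d-1}$ distinct weights.

Different ideals act on different tensor factors of $W_{J'}$, so these counts multiply. By Lemma~\ref{lem:mpo}, all these Cartan subalgebras lie in $\g_{[1-c',n+c']}$. Together they have at most $k^{n+2c'}$ weights on $W$. Taking logarithms proves the bound.
\end{proof}

\section{Dichotomy Over All Domain Sizes}\label{sec:final}

\begin{thm}[Main Theorem and Growth Gap -- formal]\label{thm:formal}
For every gate family and every vacuum, exactly one of the conclusions of Theorems~\ref{thm:M} and~\ref{thm:U} holds. In the first case $\dim\g_{[1,n]}$ is $O(n)$ or $\Theta(n^2)$. In the second it is $2^{\Theta(n)}$.
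\end{thm}
\begin{proof}
Either there is a thin factor for some $q$ or there is none, so at least one conclusion holds.

The two-qubit generators $XY,YX,YZ,ZY$ on a line of $r\ge4$ qubits generate $\fso(2^r)$ \cite[the algebra $\mathfrak a_{16}$]{WKKB}. So in Theorem~\ref{thm:U} the vector $C|0^m\rangle$ ranges over the whole real unit sphere. By \eqref{eq:state}, the orbit of $\zeta^{\otimes m}$ in $W_{[1,bm]}$ has dimension at least $4^m-1$. This gives exponential growth. Under the conclusion of Theorem~\ref{thm:M}, every orbit in $W_{[1,n]}$ has dimension $O(n^2)$. So the two conclusions exclude each other.

Suppose there is no thin factor. The center of $\g_{[1,n]}$ has dimension $O(n)$, because the generators span the abelianization. Short ideals contribute $O(n)$. Each extended ideal contributes $O(n^2)$ by Theorem~\ref{thm:rigid}(ii), and contributes $\Omega(n^2)$ through the elements $E(w_i,w_j)$ of Lemma~\ref{lem:mpo}.
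\end{proof}

For computational statements, assume that $\K$ is compact and that $\h$ and $\xi$ are defined over the algebraic numbers. Fix the following data, all with algebraic entries:
\begin{itemize}
\item a finite set $\mathcal S\subset\K$ of gates;
\item a unit vector $\zeta\in W_{[1,b]}$;
\item an observable $A$ in the associative algebra generated by the gates on $[1,b]$.
\end{itemize}
The problem $\mathrm{Exp}(\mathcal S,\zeta,A)$ takes as input $m$ in unary, a block number $j$, and a circuit $C$ over $\mathcal S$ on $bm$ sites. It asks for
\[
\langle\zeta^{\otimes m}|C^\dagger A_jC|\zeta^{\otimes m}\rangle .
\]
This is the Holant of a planar network on domain size $k$, obtained by stacking $C$, $A_j$ and $C^\dagger$.

\begin{thm}[Dichotomy -- formal]
In case (M), every problem $\mathrm{Exp}(\mathcal S,\zeta,A)$ is solvable in polynomial time. In case (U), some such problem is $\#\mathsf P$-hard, and is $\mathsf{BQP}$-hard to approximate within a fixed additive constant.
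\end{thm}
\begin{proof}
The algebras $\g_J$, their factors and their modules are defined over the algebraic numbers, so all our constructions can be carried out there. Each algorithm or reduction below uses finitely many constants, and hence works in a fixed number field.

\emph{Case (M).} Write $A_j$ as a polynomial of fixed degree in generators $h$. Then $C^\dagger A_jC$ is the same polynomial in the elements $C^\dagger hC$. The difference $C^\dagger hC-h$ lies in $[\g,\g]$, and we compute its component in each simple ideal.

Only boundedly many short ideals have a nonzero component, namely those whose support contains the bond of $h$. For these we multiply the bounded-size matrices by which the gates act on the ideal.

For an extended ideal, a gate on bond $x$ acts on $U$ as the identity plus an operator supported on $N_x$. This operator is determined by the adjoint action of the gate on $\fj$, so it has algebraic entries. By periodicity, these operators and the inner products of the spanning vectors form a finite table. We can therefore conjugate $\sigma(h)$ by the gates one at a time. We obtain the component as a combination of operators $uv^\dagger$, with coefficients of polynomial bit length.

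By Lemma~\ref{lem:mpo}, each $C^\dagger hC$ is now written as a combination of polynomially many matrix product operators of bounded bond dimension. The same is then true of $C^\dagger A_jC$. The expectation of each term in the product state $\zeta^{\otimes m}$, padded with $\xi$, is a product of bounded-size transfer matrices.

\emph{Case (U).} The Hadamard, NOT, Toffoli and swap gates, acting on any of the four qubits of two adjacent registers, lie in $\mathrm{SO}(16)$. The map $X\mapsto E_1(X)$ integrates to a homomorphism from $\mathrm{Spin}(16)$ defined over the algebraic numbers. So the corresponding operators on $W$ are algebraic. Being a product of a given sequence of gates from $\K$ is a semialgebraic condition. By the Tarski--Seidenberg theorem, the finitely many circuits $\widehat O$ can be chosen with algebraic gates. Let $\mathcal S$ be the set of these gates, and take $\zeta$ and $A=\eta$ from Theorem~\ref{thm:U}.

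By \eqref{eq:read}, the problem then computes output probabilities of Hadamard--Toffoli circuits. Evaluating a formula reversibly on a uniform superposition shows that these are $\#\mathsf P$-hard to compute. They are $\mathsf{BQP}$-hard to approximate because this gate set is universal \cite{Shi}.
\end{proof}

When the conservation laws come from a symmetry group, no vacuum needs to be specified.

\begin{cor}\label{cor:sym}
Let $\Gamma\subset\mathrm U(H)$ be a group. Suppose that for all large $n$, the gates on $n$ sites generate, as an associative algebra, all operators commuting with the diagonal action of $\Gamma$. Then exactly one of the following holds.
\begin{itemize}
\item The Lie algebra generated on $H^{\otimes n}$ has dimension $O(n^2)$, and every irreducible sector embeds into matchgates as in Theorem~\ref{thm:M}.
\item It has dimension $2^{\Theta(n)}$, and the family is universal as in Theorem~\ref{thm:U}.
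\end{itemize}
\end{cor}
\begin{proof}
Let $\xi$ be a sufficiently high tensor power of the antisymmetric unit vector in $H^{\otimes k}$. It transforms by a character of $\Gamma$, so it is a vacuum by Lemma~\ref{lem:vac}. The space $W_J$ consists of all vectors that transform by the corresponding character, and it is invariant under permutations of sites.

Given $I$, take $J$ large and permute the sites so that those of $I$ belong to different antisymmetric vectors. The resulting vector of $W_J$ has a reduced state of full rank on $I$. Hence every sector of $H^{\otimes I}$ occurs in $W$, and $\g_I$ is the full Lie algebra generated on $H^{\otimes I}$. Now apply Theorem~\ref{thm:formal}.
\end{proof}

\begin{remark}
Suppose the family contains the one-site phase gates $e^{it|\xi\rangle\langle\xi|}$ on both sites. Then the universal computation can start from the vacuum itself. Indeed, $\xi^{\otimes b}$ is the unique top eigenvector of $\sum_x|\xi\rangle\langle\xi|_x\in\g_{[1,b]}$, so it is a highest weight vector for some Borel subalgebra. We may choose $\zeta$ to be one as well, for a Borel subalgebra making $\eta$ dominant. All highest weight lines form a single orbit of the circuits on $[1,b]$.
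\end{remark}

\begin{remark}\label{rem:walls}
The growth gap can fail if all sectors are taken together. On the domain $\{0,1,w\}$, let $\h$ be generated by $|01\rangle\langle10|$, its adjoint, $|w1\rangle\langle w1|$ and $|1w\rangle\langle1w|$. The symbols $w$ are immobile walls.

Consider the operators $f_x^\dagger f_y$ with $a\le x,y\le b$, multiplied by the projector onto ``no wall in $[a,b]$'', and optionally by the projectors onto a wall at $a-1$ and at $b+1$. These $O(n^4)$ operators span a Lie algebra containing the generators. Conversely, commutators of generators produce $f_a^\dagger f_b$ with both walls, and from it a copy of $\fsl_{b-a+1}$. The copies for different $(a,b)$ are linearly independent, as one sees on states whose only walls are at $a-1$ and $b+1$. So the Lie algebra on $H^{\otimes n}$ has dimension $\Theta(n^4)$, although the dynamics is free in every sector.
\end{remark}

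\end{document}
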